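\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bO}{\boldsymbol\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Quantization of the chiral central charge of 2D invertible states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
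The edge of a two-dimensional gapped system at temperature $T$ is expected to carry an energy current $\pi cT^2/12$, and field theory predicts that for an invertible state the chiral central charge $c$ is a multiple of $1/2$. We prove this quantization for all invertible states of lattice fermions and spins. We assume no symmetry, no translation invariance, no smallness of the interaction and no conformal invariance of the edge. The current is measured in Gibbs states of parent Hamiltonians whose couplings grow slowly with the distance from the edge. The number $2c$ is an additive integer-valued invariant of invertible phases, and it takes every integer value. In particular, the $p+ip$ superconductor generates a direct summand $\Z$ of the group of these phases.
\end{abstract}

\section{Introduction}

A state of an infinite quantum lattice system is invertible if, after stacking with a suitable second state, a local evolution turns it into a product. Kitaev proposed that the invertible states of all dimensions form a spectrum, so that loops of states correspond to states of one dimension less \cite{KitaevTalk}; rigorous models are given in \cite{Kubota,JST}. For loops of symmetric spin chains the correspondence was proved by Bachmann, De Roeck, Fraas and Jappens \cite{BDFJ}, who showed that the pumped charge is a complete invariant. Like the Hall conductance \cite{HM,KSHall}, the pumped charge is a quantized transport coefficient, and it owes its quantization to the compactness of a symmetry group.

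This paper concerns the transport coefficient that needs no symmetry. In two dimensions, an edge at temperature $T$ should carry the energy current $\frac{\pi}{12}cT^2$, where $c$ depends only on the bulk phase \cite{KaneFisher,ReadGreen,CHZ}. The cobordism classification \cite{KTTW,FreedHopkins} predicts that $c\in\frac12\Z$ for invertible states of fermions and $c\in8\Z$ for bosons. Since energy generates a non-compact group, the arguments that work for charge do not apply.

Kitaev \cite[App.~D]{Kitaev06} and Kapustin and Spodyneiko \cite{KSthermal} gave microscopic definitions of $c$ as a real number, under assumptions on the thermal states of the system. The modular commutator \cite{KSKA} is another real-valued candidate; it needs a Markov-type assumption to be robust \cite{GassLevin,Yang}. On the topological side, Sopenko \cite{Sopenko24} constructed from permutation defects an index of finite order, which detects the Chern number of free fermions modulo $48$. He later refined it to a sequence of phase factors that conjecturally determines $c$ \cite{Sopenko25}. The existence of an integer-valued invariant is stated as a conjecture in \cite{Sopenko25,Kubota}.

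Our main result, Theorem~\ref{thm:main}, is that the edge current of every invertible state is quantized, with $c\in\frac12\Z$. Free fermions show that the unit $\frac12$ is optimal. In the spirit of \cite{Kitaev06}, we model the edge by couplings that grow with the distance from it, so that the bulk is effectively at zero temperature. The terms near the edge are arbitrary. We do not prove the stronger condition $c\in8\Z$ expected for bosons, nor that $c$ is a complete invariant, and we do not discuss the Kubo formula of a prescribed gapped Hamiltonian.

Here is the idea in heuristic terms. The partition function of a closed edge lives on a torus of space and imaginary time. If the spatial circle is closed with a shift $\theta$ in imaginary time, then at $T=1$ the partition function acquires a factor $e^{iJ\theta}$, where $J$ is the current. A shift by two periods gives back the same torus with the same fermionic boundary conditions. Hence $e^{2iJ}$ must be a phase $\lambda$ contributed by the bulk. This is the global anomaly argument of field theory \cite{GolkarSethi,NRN}. We carry it out on the lattice, by writing the Gibbs state as an average over random quantum circuits. The phase $\lambda$ becomes a word in partial swaps, and a comparison of $p$ copies with a single copy shows that the order of $\lambda^{p^2-1}$ is a power of $p$. Taking $p=3,5$ gives $\lambda^{24}=1$. This last step is modelled on the spin $\frac c{24}(p-\frac1p)$ of twist fields \cite{Knizhnik} and on its use in \cite{Sopenko24}.

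\subsection*{Plan of the paper}
Section~\ref{sec:setup} contains the setup and Section~\ref{sec:results} the results. Tools are collected in Section~\ref{sec:prelim}. Sections~\ref{sec:current}, \ref{sec:phase} and \ref{sec:twisted} contain the three parts of the proof, which are combined in Section~\ref{sec:proofs}; see Section~\ref{sec:overview} for an overview. Free fermions are treated in the appendix.

\section{Setup}\label{sec:setup}

\subsection{Algebras}
Each site of $\Z^2$ carries a $\Z_2$-graded Hilbert space, of uniformly bounded dimension. Spin systems have trivial grading. Tensor products and swaps are graded, $\cA$ is the quasi-local algebra, $\cA_X$ is the algebra of a region $X$, and $E_X$ is the tracial conditional expectation onto $\cA_X$. All states and operators that we use are even, so operators with disjoint supports commute. We write $\Pi$ for the parity operator of a finite system and $\Str A=\Tr(\Pi A)$. Distances are graph distances, and $B(x,s)$ is a ball.

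Let $\cF$ be the set of positive non-increasing functions on $[1,\infty)$ that decay faster than every power. The symbols $C$ and $F$ denote a constant and an element of $\cF$. They may change from line to line, and they never depend on the size of the system.

\subsection{Almost local evolutions}
As in \cite{BDFJ}, an almost local evolution is an automorphism $\alpha$ generated in unit time by a time-dependent even interaction with
\[
\sup_{s,x}\sum_{S\ni x}\frac{\|H_S(s)\|}{f(1+\diam S)}<\infty\qquad\text{for some }f\in\cF .
\]
These automorphisms form a group. By the Lieb--Robinson bound \cite{NSY,NSYf}, if $A\in\cA_X$ and $Y$ is the $s$-neighbourhood of $X$, then
\begin{equation}\label{eq:LR}
\|\alpha(A)-E_Y\alpha(A)\|\le|X|\,F(s)\,\|A\|.
\end{equation}
The same bound holds if $A$ also acts on an ancilla.

\subsection{States}
A product state $\phi$ is a product of pure on-site states. We choose the gradings so that the corresponding vectors $|0\rangle_x$ are even.

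\begin{definition}[Invertible state]
A pure state $\psi$ on $\cA$ is \emph{invertible} if $\psi\otimes\psi'=\phi\circ\alpha$ for a pure state $\psi'$ on a second lattice algebra $\cA'$, a product state $\phi$ and an almost local evolution $\alpha$.
\end{definition}

Two states are in the same \emph{phase} if, after stacking with product states and an on-site identification of the algebras, they differ by an almost local evolution. The phases of invertible states form an abelian group $\mathrm{Inv}$ under stacking.

\section{Edge currents}\label{sec:results}

\subsection{Edge Hamiltonians}
Let $\Lambda_L=[-L,L]^2\cap\Z^2$. The \emph{depth} of a site is $\delta_x=\dist(x,\Lambda_L^c)$. We fix $\eta=1/20$.

\begin{definition}[Edge Hamiltonian]\label{def:edge}
An \emph{edge Hamiltonian} for $\psi$ is a sequence $K_L=\sum_{x\in\Lambda_L}k_x$ with the following properties, for some $C$, $\kappa>0$ and $F\in\cF$ independent of $L$.
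\begin{enumerate}
\item $k_x$ is supported in $\Lambda_L\cap B(x,C\delta_x^\eta)$, and $0\le k_x\le C\delta_x^\eta$.
\item $\psi(k_x)\le F(\delta_x)$.
\item If $0\le A\le1$ acts on $B(x,\delta_x^\kappa)$ and on any finite-dimensional ancilla, then
\[
A\le C\,(\psi\otimes\id)(A)+C\delta_x^{-\kappa}k_x+F(\delta_x).
\]
\end{enumerate}
\end{definition}

Thus $\psi$ has almost no energy in the bulk, and a local deviation from $\psi$ costs an energy that grows with the depth. At bounded depth the last two conditions are void. Every invertible state has edge Hamiltonians, see Section~\ref{sec:example}.

The energy current from $x$ to $y$ is $i[k_x,k_y]$. Fix a generic point of $(0,1)^2$ as the centre of the square. Let $2\pi\Delta(x,y)$ be the counterclockwise angle swept around it by the segment from $x$ to $y$. The current that circulates in the square is
\begin{equation}\label{eq:current}
\cJ_L=\frac12\sum_{x,y}\Delta(x,y)\,i[k_x,k_y].
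\end{equation}
It differs from the current through any ray from the centre by a commutator with $K_L$. So the two have the same expectation in the Gibbs state $\varrho_{L,T}\propto e^{-K_L/T}$.

\subsection{Quantization}

\begin{theorem}[Quantization of the edge current]\label{thm:main}
For every invertible state $\psi$ there is a number $c(\psi)\in\frac12\Z$ such that, for every edge Hamiltonian for $\psi$ and every $T>0$,
\[
\lim_{L\to\infty}\varrho_{L,T}\Big(\big(\cJ_L-\tfrac{\pi}{12}\,c(\psi)\,T^2\big)^2\Big)=0.
\]
\end{theorem}

\begin{theorem}[An integer invariant]\label{thm:index}
The map $\psi\mapsto c(\psi)$ has the following properties.
\begin{enumerate}
\item $c(\psi_1\otimes\psi_2)=c(\psi_1)+c(\psi_2)$.
\item $c(\psi)$ depends only on the phase of $\psi$.
\item $c(\psi)=\nu/2$ for a translation-invariant gapped ground state of free Majorana fermions with Chern number $\nu$.
\item $\mathrm{Inv}\cong\Z\oplus\ker c$, and the first summand is generated by the $p+ip$ state $(\nu=1)$.
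\end{enumerate}
\end{theorem}

In particular, interactions produce no new values of the thermal Hall current of an invertible state. Also, the $p+ip$ phase is not a stack of $n\ge2$ copies of any invertible phase.

\subsection{Example}\label{sec:example}
Let $n^0_y=1-|0\rangle\langle0|_y$. If $A\ge0$ acts on $Y$ and an ancilla, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:basic}
A\le2(\phi\otimes\id)(A)+2\|A\|\Big(1-\prod_{y\in Y}(1-n^0_y)\Big)
\le2(\phi\otimes\id)(A)+2\|A\|\sum_{y\in Y}n^0_y .
\end{equation}
The operators $h_y=(\id\otimes\psi')(\alpha^{-1}(n^0_y))\in\cA$ are positive, and $\psi(h_y)=0$. For $\kappa=1/60$ and a large constant $r_0$, put
\begin{equation}\label{eq:example}
k_x=\delta_x^\kappa\,E_{B(x,3\delta_x^\kappa)}\Big(\sum_{y\in B(x,2\delta_x^\kappa)}h_y\Big)\qquad\text{if }\delta_x\ge r_0,
\end{equation}
and $k_x=0$ otherwise. The first two conditions of Definition~\ref{def:edge} follow from \eqref{eq:LR}. For the third, apply \eqref{eq:basic} to the truncation of $\alpha(A)$ to $B(x,2\delta_x^\kappa)$, and then apply $\alpha^{-1}$ and $\id\otimes\psi'$.

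\subsection{Overview of the proof}\label{sec:overview}
In Section~\ref{sec:current} we show that the current at $T=1$ concentrates at a number $J$ that does not depend on the Hamiltonian or on the shape of the sample. This allows us to replace the square by an $N$-fold cover of the plane, branched over a small hole. There the edge has length of order $N$, and locality errors are summable on each sheet. In Section~\ref{sec:phase} we define the bulk phase $\lambda$ and prove $\lambda^{24}=1$. In Section~\ref{sec:twisted} we construct a twisted partition function with $Z(\theta+2)=\lambda Z(\theta)$. Its low derivatives at $0$ are asymptotically those of a multiple of $e^{iJ\theta}$, and its derivative of order $N/2$ is at most $C^N$. So only boundedly many Fourier modes matter, and $J$ must be one of their frequencies.

\section{Technical preliminaries}\label{sec:prelim}

We fix an invertible state $\psi$ and put $\eps=1/100$. We call $\cA$ and $\cA'$ the first and the second \emph{layer}.

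\subsection{Surfaces and frames}
We use a doubling trick from \cite{ANW}. Let $\sigma_x$ swap the site $x$ of two copies of $\cA\otimes\cA'$. The unitaries $u_x=(\id\otimes\alpha)(\sigma_x)$ commute, and $\prod_x\Ad u_x$ maps $\phi\otimes\phi$ to $(\phi\circ\alpha)\otimes(\phi\circ\alpha^{-1})$. Absorbing the last factor into $\psi'$, we may assume that
\[
\psi\otimes\psi'=\phi\circ\prod_x\Ad u_x ,
\]
where each $u_x$ is within $F(s)$ of a unitary supported in $B(x,s)$.

A \emph{surface} is a graph of bounded degree with a map to $\Z^2$ and a Lipschitz depth function $\delta\ge1$. We require that $B(v,\delta_v/C)$ is mapped isometrically onto a ball whenever $\delta_v\ge C$. Each site carries both layers of its image, and operators in such balls are identified with operators on $\Z^2$. Definition~\ref{def:edge} and \eqref{eq:example} then make sense on surfaces.

\begin{lemma}\label{lem:frame}
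Let $0<\kappa'\le\eps$. On every surface there is a unitary circuit $U$, called a \emph{frame}, such that the light cones of each site $v$ lie in $B(v,\delta_v^{\kappa'})$ and the state $\Omega=U|0\rangle$ satisfies
\begin{equation}\label{eq:frame}
|\Omega(A)-(\psi\otimes\psi')(A)|\le F(\delta_v)\|A\|\qquad\text{for $A$ supported in }B(v,\delta_v^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
For each $v$ of sufficiently large depth, truncate $u_v$ to a unitary gate in $B(v,\delta_v^{\kappa'/4})$. This gate overlaps at most $C\delta_v^{\kappa'/2}$ others. A greedy colouring therefore gives it a colour at most $C\delta_v^{\kappa'/2}$, different from the colours of the gates it overlaps. Apply the gates in the order of their colours. Light cones then have radius at most $C\delta_v^{3\kappa'/4}$. For \eqref{eq:frame}, replace the polynomially many gates in the light cone of $A$ by the exact $u_x$. These commute, and the remaining $u_x$ commute with $A$ up to a total error $F(\delta_v)\|A\|$.
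\end{proof}

We write $n_v=Un^0_vU^*$. Conjugation by $U$ turns \eqref{eq:basic} into the same inequality for $\Omega$ and the $n_v$, with $Y$ the support of $U^*AU$.

\subsection{Resets}
For a region $X$, define the \emph{resets}
\[
P_X=\prod_{v\in X}(1-n_v),\qquad a_X=(\id\otimes\Omega|_{\cA'})(P_X),\qquad a'_X=(\Omega|_{\cA}\otimes\id)(P_X).
\]
They are positive contractions, acting on both layers, on the first layer and on the second layer respectively. An \emph{environment} consists of additional copies of the two-layer system. The vector $\bO$ is the product of the vectors $\Omega$ of the system and of all environments. We write $b$ for the local radius of the light cones of $U$.

\begin{lemma}\label{lem:reset}
Each reset is the vacuum expectation, in an environment, of a unitary $s=s^*$, called its \emph{dilation}, with the following properties.
\begin{enumerate}
\item $s=G\sigma G^*$. Here $\sigma$ is an on-site swap in $X$, which exchanges the relevant layers of the system with a part of the environment called the \emph{slot}. The circuit $G$ lies within distance $Cb$ of $\partial X$ and has light cones of radius $Cb$.
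\item $\|s\bO-\bO\|^2\le\sum_{v\in X}F(\delta_v)$.
\item $\bO(s\,n_v\,s)\le F(\delta_v)$, for the projection $n_v$ of any of the copies.
\end{enumerate}
\end{lemma}

\begin{proof}
For $P_X$, let $\sigma$ swap the system with one copy in $X$, and put $s=(U\otimes U)\sigma(U\otimes U)^*$. Then $s\bO=\bO$. The gates outside the light cone of $\partial X$ commute through $\sigma$ and cancel, which gives the first item.

For $a_X$ use the same formula, with the second layer of the system replaced by that of a further copy. Let $\bO'$ be obtained from $\bO$ by exchanging these two second layers. Then $s\bO'=\bO'$, and by \eqref{eq:frame} the states $\bO$ and $\bO'$ agree near $v$ up to $F(\delta_v)$. This gives the third item. The second follows from
\[
\|s\bO-\bO\|^2=2\,\Omega(1-a_X)\le2\sum_{v\in X}(\Omega|_\cA\otimes\Omega|_{\cA'})(n_v).
\]
The case of $a'_X$ is symmetric.
\end{proof}

Consequently, a path of wires followed backwards into $s$ at a site $v$ either ends in the environment or leaves $s$ within distance $Cb$ of $v$. It always ends if $v$ lies in $X$ at distance more than $Cb$ from $\partial X$.

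\subsection{Samples}\label{sec:samples}
We use two kinds of finite two-layer systems, called \emph{samples}. Each has a frame, a Hamiltonian $H=\sum_vH_v$, a current $\cJ$, a size $\ell$ and a base point $z$ on the horizontal axis.

\paragraph{Squares.} The surface is $\Lambda_L$, with $\ell=L$, $z=(-L,0)$ and $\cJ=\cJ_L$. We put $H_v=k_v+k'_v$, where $k_v$ belongs to a given edge Hamiltonian and $k'_v$ is \eqref{eq:example} for $\psi'$. The frame has $\kappa'=\min(\kappa,\eps)$.

\paragraph{Covers.} Let $N$ be large and even, let $R\ge N$, and put $\ell=N$. Take the $N$-fold cyclic cover of $\{x:|x-z|\ge2\}$, with depth $r=|x-z|$, and lift to it a frame with $\kappa'=\eps$. Keep the sites with $r\le5R$ and the gates with $r\le4R$. Then \eqref{eq:frame} holds for $r\le3.9R$, which is all that we need. With $a_v=a_{B(v,r_v^{4\eps})}$, put
\[
k_v=r_v^\eps(1-a_v)\quad\text{for }r_0\le r_v\le\tfrac72R,
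\]
and $k_v=0$ otherwise. Define $a'_v$ and $k'_v$ likewise, and let
\[
H_v=k_v+k'_v+1_{r_v\ge3R}\;r_v^\eps\,n_v .
\]
By \eqref{eq:basic} and Lemma~\ref{lem:reset}, the terms $k_v,k'_v$ with $r_v\le\frac72R$ satisfy Definition~\ref{def:edge} with $\kappa=\eps$.

Let $\omega\in\R/N\Z$ be the clockwise angle around $z+(0,\frac12)$, measured in turns from the positive horizontal direction. The $j$-th \emph{sheet} is $V_j=\{j<\omega<j+1\}$, and the $j$-th \emph{seam} separates $V_j$ from $V_{j+1}$. The current is
\[
\cJ=\frac1N\sum_jI_j,\qquad I_j=\sum_{u\in V_j,\;v\in V_{j+1}}i[k_u,k_v].
\]

\medskip
In both cases $\cJ$ has the form \eqref{eq:current}, with $|\Delta(u,v)|\le C\delta_v^2/\ell$ for overlapping terms, and at most $C\ell s^2$ sites have depth at most $s$. Moreover, $H_v$ is supported in $B(v,C\delta_v^\eta)$, and for some $\kappa>0$
\begin{equation}\label{eq:S}
0\le H_v\le C\delta_v^\eta,\qquad\Omega(H_v)\le F(\delta_v),\qquad n_v\le C\delta_v^{-\kappa}H_v+F(\delta_v).
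\end{equation}
The last bound follows by using the third condition of Definition~\ref{def:edge} once in each layer. We write $\cZ=\Tr e^{-H}$ and $\varrho=e^{-H}/\cZ$. For covers,
\begin{equation}\label{eq:Zlower}
\cZ\ge e^{-\Omega(H)}\ge e^{-CN}.
\end{equation}

\subsection{The bulk is cold}

\begin{lemma}\label{lem:cold}
If the terms of $H$ are supported as above and satisfy \eqref{eq:S}, then $\varrho(n_v)\le F(\delta_v)$.
\end{lemma}

\begin{proof}
Conjugate by $U^*$, so that $\Omega$ is a product. Let $\delta=\delta_v$ be large, let $Y=B(v,t)$ with $t\le\delta^{1/2}$, and put $e(t)=\sum_{u\in Y}\varrho(n_u)$. Let $\varrho'=\Omega_Y\otimes\varrho_{Y^c}$. The Gibbs variational principle and subadditivity of the entropy $S$ give, for every $\mu>0$,
\[
\varrho(H)-\varrho'(H)\le S(\varrho)-S(\varrho')\le\sum_{u\in Y}S(\varrho_u)\le\mu\,e(t)+C|Y|e^{-\mu}.
\]
Only the terms whose balls meet $Y$ contribute on the left. By \eqref{eq:S}, their expectation in $\varrho$ is at least $C^{-1}\delta^\kappa e(t)-F(\delta)$. By \eqref{eq:basic}, their expectation in $\varrho'$ is at most $C\delta^{3\eta}(e(t+C\delta^\eta)-e(t))+F(\delta)$. Choosing $\mu$ to be a small multiple of $\delta^\kappa$, we get
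\[
e(t)\le(1-C^{-1}\delta^{-3\eta})\,e(t+C\delta^\eta)+F(\delta).
\]
This can be iterated $C^{-1}\delta^{1/2-\eta}$ times from $t=0$, and $4\eta<\frac12$.
\end{proof}

By \eqref{eq:basic}, it follows that any product $O$ of boundedly many terms $k_u$ near $v$ satisfies
\begin{equation}\label{eq:small}
\varrho(O^*O)\le F(\delta_v).
\end{equation}
In a product of two commutators from $\cJ$, the factors either commute or are near each other. So \eqref{eq:small} holds for the product with the larger of the two depths, and summation gives $\varrho(\cJ^4)\le C$.

We will also use the following consequence of the Araki--Lieb--Thirring inequality for Schatten norms:
\begin{equation}\label{eq:ALT}
\|A\varrho^s\|_{1/s}\le\varrho(A^2)^s\qquad(A=A^*,\ \|A\|\le1,\ 0<s\le\tfrac12).
\end{equation}

\section{The current does not depend on the sample}\label{sec:current}

\subsection{Regluing two samples}
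Energy conservation forces the current to be constant along a closed edge \cite{Kitaev06,KSBloch}. We apply this to a single edge made from two independent samples.

\begin{proposition}\label{prop:J}
There is a number $J$ such that $\varrho((\cJ-J)^2)\to0$ as $\ell\to\infty$, both for the squares of any edge Hamiltonian and for the covers with a fixed base point, uniformly in $R\ge N$.
\end{proposition}

\begin{proof}
Consider two sequences of samples with uniform constants, sizes $\ell_1,\ell_2\to\infty$, and base points at distance at most $1$. Let $H=H_1+H_2$ and $\varrho=\varrho_1\otimes\varrho_2$. We claim that
\begin{equation}\label{eq:compare}
\varrho\big((\cJ_1-\cJ_2)^2\big)\to0.
\end{equation}
Since the samples are independent, both variances and the difference of the means then tend to zero. Hence the means for the covers at $z$ converge, and the limit $J$ is the same for neighbouring $z$. Comparing $\Lambda_L$ with a sufficiently large cover at $(-L,0)$ then proves the proposition. It remains to show \eqref{eq:compare}.

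\emph{The joined surface.} Let $\rho=\lfloor\min(\ell_1,\ell_2)/20\rfloor$ and $z'=z+(\rho,0)$. Up to a bounded set, each sample contains a copy of the cone $z+\{|x_2|\le x_1\le3\rho\}$; in a cover we take the one around $\omega=0$. Let $\mathcal C$ be the union of the two cones and of bounded neighbourhoods of their tips. Cut both samples between the rows $x_2=0$ and $x_2=1$, from the edge to $z'$, and reglue them crosswise. Give the result the depth
\[
\hat\delta=\min\big(\delta,\,1+\dist(\cdot,z')\big),
\]
which is comparable to $\delta$ outside $\mathcal C$.

Outside $\mathcal C$ keep all terms, gates and colours. Inside $\mathcal C$ use the terms \eqref{eq:example} in each layer, and the gates of Lemma~\ref{lem:frame} with the smaller of the two exponents, both for the depth $\hat\delta$. This gives a Hamiltonian $\hat H$ satisfying \eqref{eq:S}, with first-layer terms $\hat k_v$, Gibbs state $\hat\varrho$ and partition function $\hat\cZ$.

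Conjugate each system by the inverse of its frame. Then $H$ and $\hat H$ act on the same space. Their terms agree outside the $C\delta^\eta$-neighbourhood $\mathcal X$ of $\mathcal C$ and of the two rays that contain the cuts (in a square, the ray ends at the centre). The set $\mathcal X$ has at most $Cs^2$ sites with $\hat\delta\le s$.

\emph{Relative entropy.} We have $S(\varrho\|\hat\varrho)=\varrho(\hat H-H)+\log(\hat\cZ/\cZ)$. By Lemma~\ref{lem:cold} and \eqref{eq:basic}, the first term is at most $\sum_{v\in\mathcal X}F(\hat\delta_v)\le C$.

For the second term, let $\varrho'$ be $\hat\varrho$ with the sites of $\mathcal C$ put in the state $|0\rangle$. Then $\varrho'(n_v)\le F(\delta_v)$ for all $v$, so $\varrho'(H)\le\hat\varrho(\hat H)+C$. Also
\[
S(\varrho')\ge S(\hat\varrho)-\sum_{v\in\mathcal C}S(\hat\varrho_v)\ge S(\hat\varrho)-C .
\]
The variational principle gives $\log(\hat\cZ/\cZ)\le C$. Thus $S(\varrho\|\hat\varrho)\le C$, and by monotonicity of the relative entropy every projection $Q$ obeys
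\begin{equation}\label{eq:contiguity}
\varrho(Q)\le C/\log(1/\hat\varrho(Q)).
\end{equation}

\emph{Conservation of energy.} Let $\vartheta_i\in[0,1)$ be the angular coordinate of sample $i$, starting at the cut. It is the polar angle over $2\pi$ in a square, and $j/N$ on the sheet $V_j$ of a cover. In both cases it is near $0$ below the cut and near $1$ above it. Put $g=\vartheta_1$ on the first sample and $g=1-\vartheta_2$ on the second, except that $g=0$ within distance $\rho/2$ of $z'$ and on the part $r\ge R$ of a cover.

The two definitions match along the reglued cut. So for nearby terms, $|g_u-g_v|\le C\hat\delta_v^2/\rho$ in $\mathcal X$, and $|g_u-g_v|\le C\delta_v^2/\ell_i$ elsewhere in sample $i$. Let
\[
X=\sum_vg_v\hat k_v,\qquad Y=i[\hat H,X]=\tfrac12\sum_{u,v}(g_v-g_u)\,i[\hat k_u,\hat k_v].
\]
In an eigenbasis of $\hat H$, the inequality $E^2\le C(E+E^3)\tanh(E/2)$ gives
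\[
\hat\varrho(Y^2)\le C\,|\hat\varrho([X,Y])|+C\,|\hat\varrho([Y,[\hat H,Y]])|.
\]
In the commutator of $X$ with the $(u,v)$ term of $Y$ we may replace $g_w$ by $g_w-g_u$, because $\hat\varrho$ is stationary. Both expectations are then sums of local terms with two increments of $g$. By \eqref{eq:small}, $\hat\varrho(Y^2)\le C/\rho$.

Let $D$ be $\cJ_1-\cJ_2$ without the terms in $\mathcal X$. By \eqref{eq:small}, both $\hat\varrho((D-Y)^2)$ and $\varrho((D-\cJ_1+\cJ_2)^2)$ tend to zero. So $D\to0$ in probability under $\hat\varrho$, and by \eqref{eq:contiguity} also under $\varrho$. Since $\varrho(D^4)\le C$, as for $\cJ$, this proves \eqref{eq:compare}.
\end{proof}

\subsection{Moments}
On a cover, define the Duhamel functions
\[
\langle O_1;\dots;O_m\rangle=\cZ^{-1}\,\partial_{z_1}\cdots\partial_{z_m}\Tr e^{-H+\sum_iz_iO_i}\big|_{z_i=0}.
\]
They are time-ordered correlations, integrated over $m$ imaginary times in $[0,1]$. Let $I_j^\rho$ be the part of $I_j$ with $r_u,r_v\le\rho$.

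\begin{lemma}\label{lem:moments}
Fix $m$. The average of $\langle I^\rho_{j_1};\dots;I^\rho_{j_m}\rangle$ over all $m$-tuples of distinct, pairwise non-adjacent seams tends to $J^m$ as $N,\rho\to\infty$, uniformly in $R\ge N$.
\end{lemma}

\begin{proof}
Take single terms $c_l=i[k_{u_l},k_{v_l}]$, $l=1,\dots,m$, at different seams, and suppose that $c_1$ has the largest depth $r$. We have $\pm i[k_u,k_v]\le k_u^2+k_v^2$. So for real $|z_l|\le1/(Cr)$, the Hamiltonian $H-\sum_{l\ge2}z_lc_l$ still satisfies \eqref{eq:S} after regrouping its terms. By \eqref{eq:small}, the function
\[
\cZ^{-1}\Tr\big(c_1\,e^{-H+\sum_{l\ge2}z_lc_l}\big)
\]
is at most $F(r)$ in modulus on this real cube. By H\"older's inequality it is at most $Cr$ on the corresponding polydisc. The two-constants theorem in each variable, followed by Cauchy's estimate, gives $|\langle c_1;\dots;c_m\rangle|\le F(r)$. Hence $\rho$ may be replaced by a fixed $\rho_0$, at the cost $F(\rho_0)$.

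As $N\to\infty$, we may then average over all tuples of seams. This gives the Duhamel function of $m$ copies of $J+A$, where $A=N^{-1}\sum_jI_j^{\rho_0}-J$. The norm of $A$ is polynomial in $\rho_0$. By Proposition~\ref{prop:J} and \eqref{eq:small}, $\limsup\varrho(A^2)\le F(\rho_0)$. In a term that contains $A$, some factor $A$ is next to a time gap of length at least $1/m$. By H\"older's inequality and \eqref{eq:ALT}, such a term is at most $F(\rho_0)$ in the limit. Now let $\rho_0\to\infty$.
\end{proof}

\section{The phase of a twist is a 24th root of unity}\label{sec:phase}

From now on we work on covers with a fixed base point. In this section $N\ge100$ is fixed and $R\to\infty$.

\subsection{Networks}\label{sec:networks}
Put
\[
Y'=\{\tfrac12R\le r\le3R\},\qquad Y_j=Y'\cap\{j-\tfrac14\le\omega\le j+\tfrac54\}.
\]
The large resets $A_j=a_{Y_j}$, $A'=a'_{Y'}$ and $P=P_{\{r\ge2R\}}$ are called \emph{shields}. Their dilations are $s_j$, $s'$ and $s_P$.

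An \emph{event} is an operator together with a time in $\R/2\Z$. A \emph{network} is built from the shields $A_j$ at times $t_j$, the shields $A'$ and $P$, finitely many further events, and real shifts $\theta_j$. Each first-layer event belongs to a sheet $j$ and is supported in $j-\frac12<\omega<j+\frac32$. The operators are connected as follows.

\begin{enumerate}
\item At a first-layer site with $j+\frac12\le\omega<j+\frac32$, an event with time $t$ has the \emph{local time} $t$ if it belongs to sheet $j$, and $t+\theta_j$ if it belongs to sheet $j+1$. In the second layer there are no shifts, all times lie in $(0,1)$, and $A'$ acts just before time $1$.
\item At each site and in each layer, order the events cyclically by their local times modulo $1$. A \emph{link} joins the output of each event to the input of the next. Let $t,t'$ be their local times. The \emph{duration} of the link is the number $d\in(0,1]$ with $d\equiv t'-t \bmod 1$. The link carries the parity operator of the site if $t'-t-d$ is odd. A site without events has a closed link that carries the parity. Coinciding times are understood as one-sided limits.
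\item In all networks that we use, exactly one link per layer carries the parity at each site in the support of $P$. We insert $P$ into these links, just after the parity.
\end{enumerate}

The \emph{value} $W$ of the network is its contraction as a graded tensor network. If all shifts vanish and all times lie in $(0,1)$, then $W$ is the trace of the time-ordered product of the operators, with $P$ at time $0$. Adding $1$ to the time of an event that does not overlap $P$ conjugates it by the parity, and so does not change $W$.

Let $u_j\in(-1,1]$ represent $t_{j+1}+\theta_j-t_j$ modulo $2$. The \emph{winding number} of the network is
\begin{equation}\label{eq:w}
w=\tfrac12\sum_j(\theta_j-u_j)\in\Z.
\end{equation}

We may replace each reset by its dilation, with its own environment, prepared by $U$ from the product state $|0\rangle$. The network then becomes a directed graph of gates and wires, which may contain cycles.

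\subsection{Words}
We first study shields alone, on the annulus $\frac12R\le r\le5R$. Here we keep only the gates of $U$ with $0.6R\le r\le4R$. Then $s_j$ and $s'$ are on-site swaps near the inner boundary.

We use finitely many copies of the two-layer system. A \emph{word} is a product, independent of $R$ in its form, of dilations of shields, parities of copies and permutations of copies. We pass to a subsequence in $R$ along which the vacuum expectations of all words converge. For words $X,X'$ and $\zeta\in U(1)$, write $X\simeq\zeta X'$ if $(X-\zeta X')Y\bO\to0$ for every word $Y$. This relation is compatible with products. The \emph{inner zone} is the region $r\le\frac32R$, and the \emph{rays} are the radial sides of the regions $Y_j$.

\begin{lemma}\label{lem:words}
\begin{enumerate}
\item If a word $X$ acts trivially on the inner zone, then $X\simeq\zeta$ for some $\zeta\in U(1)$. In particular, $s_P\simeq1$.
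\item Suppose that in the inner zone two words $X,Y$ act only within distance $Cb$ of two disjoint sets of rays. Then $XY\simeq YX$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugate all copies by $U^*$. Let $Q$ project onto $|0\rangle$ at all sites with $r\ge R$. By Lemma~\ref{lem:reset} and \eqref{eq:basic}, each generator $x$ satisfies
\[
x^*n_vx\le F(R)+2\sum_{u\in B(v,Cb)}n_u\qquad\text{for }r_v\ge0.8R,
\]
where the sum includes all copies. By induction, $(1-Q)X\bO\to0$ for every word $X$.

In the first case $X$ is supported in $r\ge R$, so $\|XQ-\bO(X)Q\|\to0$. This gives the claim, and $s_P\bO=\bO$.

In the second case $QXQ=X_0Q$ and $QYQ=Y_0Q$, where $X_0,Y_0$ are even and have disjoint supports in $r<R$. Both $XY\bO$ and $YX\bO$ are therefore asymptotic to $X_0Y_0\bO$.
\end{proof}

Call a circuit $X$ on the system and some environments \emph{causal} if no path of wires leads from an input of the system to an output of the system. Let $T(X)$ be its partial supertrace over the system.

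\begin{lemma}\label{lem:causal}
Let $X$ be causal, and let $\mathsf S$ swap the system with an auxiliary copy. Let $Y$ act on the system and on an environment not used by $X$. Then
\[
T(X)=X\,\mathsf S\,X^{-1}\,\mathsf S\,X\,\mathsf S,\qquad T(YX)=T(X)\,X^{-1}YX .
\]
In particular, $T(X)$ is a word if $X$ is.
\end{lemma}

\begin{proof}
Apply first the gates in the past of the outputs of the system. This gives $X=X_2\sigma X_1$, where $X_1,X_2$ do not touch the system and $\sigma$ swaps it with a set of intermediate wires. The partial supertrace of $\sigma$ is $1$, so $T(X)=X_2X_1$. The first identity follows from $\sigma(\mathsf S\sigma\mathsf S)\sigma=\mathsf S$. Both sides of the second equal $X_2(\sigma Y\sigma)X_1$.
\end{proof}

\subsection{Flips}
Let $V(t)$ be the operator on the environments given by the network of the dilated shields on the annulus, with zero shifts. It depends only on the signs of the $u_j$. If these signs are not all equal, then
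\begin{equation}\label{eq:V}
V(t)=T\Big(\Pi\,s'\,\prod_js_j\;s_P\Big),
\end{equation}
where $\Pi$ is the parity of the system, and $s_{j+1}$ acts after $s_j$ exactly when $u_j>0$. The circuit in \eqref{eq:V} is causal, because in each layer every site lies well inside some shield.

A \emph{flip} changes one time $t_j$ to $t_j+1$. It reverses the signs of $u_{j-1}$ and $u_j$. It changes $w$ by $1$, $0$ or $-1$, according to whether both, one or none of these signs were positive. If we also replace $s_j$ by $\Pi s_j\Pi$, which dilates the same shield, then the graph of gates changes only in the common support of $A_j$ and $P$.

Consider any network without further events in $r\ge\frac32R$. Take its gates in the region $r\ge\frac74R$, $j-\frac12\le\omega\le j+\frac32$, together with their past, which extends a distance $Cb$ at most. These gates contain no cycle, and they prepare a unit vector $\xi$ on their outgoing wires. Let $\xi'$ and $w'$ be the vector and the winding number after the flip. The remaining parts of the two networks are identical. Up to a deck transformation, the pair $\xi,\xi'$ depends only on $R$ and on the signs of $u_{j-1}$ and $u_j$.

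\begin{lemma}\label{lem:flip}
There is $\lambda\in U(1)$ such that $\|\lambda^w\xi-\lambda^{w'}\xi'\|\to0$ for every flip.
\end{lemma}

\begin{proof}
We may compute on the annulus, with the other signs chosen so that \eqref{eq:V} applies before and after the flip. Let $\Pi_j$ be the parity of the environment of $s_j$, so that $\Pi s_j\Pi=\Pi_js_j\Pi_j$. The words $V(t)$ and $\Pi_jV(t')\Pi_j$ are given by the same gates in the inner zone. By Lemma~\ref{lem:words},
\begin{equation}\label{eq:flip}
V(t)\simeq\zeta\,\Pi_jV(t')\Pi_j
\end{equation}
for some $\zeta\in U(1)$. Applying this to $\bO$ gives $\|\xi-\zeta\xi'\|\to0$, so $\zeta$ depends only on the two signs.

Let $\lambda$ be its value for $(+,+)$. The value for $(-,-)$ is then $\lambda^{-1}$. For $(+,-)$, the flip moves $s_j$ from the last to the first position in the product. By cyclicity of the supertrace,
\begin{equation}\label{eq:cyclic}
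T(\Pi\,s_j\,X\,s_P)=T\big(\Pi\,X\,s_P\,(\Pi s_j\Pi)\big)\simeq T\big(\Pi\,X\,(\Pi s_j\Pi)\,s_P\big),
\end{equation}
where the last step uses Lemma~\ref{lem:causal} and $s_P\simeq1$. So $\zeta=1$ for $(+,-)$, and hence also for $(-,+)$.
\end{proof}

\subsection{Replicas}

\begin{proposition}\label{prop:24}
$\lambda^{24}=1$.
\end{proposition}

\begin{proof}
We show that $\lambda^{p^3(p^2-1)}=1$ for $p=3$ and $p=5$. This suffices, since $\gcd(216,3000)=24$.

\emph{Ramps.} Consider a finite family of dilations $s_e$, each a copy of some $s_j$ with its own environment, with at least one for each $j$. Give them times $\tau_e\in\R/2\Z$ that are distinct modulo $1$ for overlapping shields. Put
\[
X(\tau)=\Pi\,s'\,\prod_e\big(\Pi^{\lfloor\tau_e\rfloor}s_e\Pi^{\lfloor\tau_e\rfloor}\big)\,s_P,\qquad\cT(\tau)=T(X(\tau)),
\]
where the product is ordered by the fractional parts of the times. By \eqref{eq:cyclic}, $\cT(\tau)$ is unchanged up to $\simeq$ when $\tau$ varies continuously subject to this distinctness.

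A \emph{ramp} is a function $j\mapsto\varphi_j\in\R/\Z$ that rises linearly from $0$ to $1$ over an interval of length $40$ and vanishes elsewhere. It can be slid continuously around the cover. Let $t_j=\frac14$ for even $j$ and $t_j=\frac34$ for odd $j$, and put $t'=t+2p\varphi$.

Passing from $t$ to $t'$ keeps all signs of the $u_j$ and lowers $w$ by $p$. Flips inside the ramp reduce $t'$ to its fractional part, so \eqref{eq:flip} gives $\cT(t')\simeq\lambda^{w(t')}V(t')$. Therefore
\begin{equation}\label{eq:ramp1}
\cT(t')\simeq\lambda^{-p}\,\cT(t).
\end{equation}

Next take $p$ shields for each $j$, at the times $\tau_{j,i}=(t_j+i)/p$ with $0\le i<p$. We claim that
\begin{equation}\label{eq:ramp2}
\cT(\tau+2\varphi)\simeq\lambda^{-1}\,\cT(\tau).
\end{equation}
For the subfamily $i=0$ this is proved like \eqref{eq:ramp1}. Add the other shields one at a time. To add $s_e$, slide the ramp away from it, and shift all times by a constant so that $s_e$ acts last. By Lemma~\ref{lem:causal}, both sides are then multiplied by a factor of the form $X^{-1}YX$. This factor involves only the shields near $s_e$, so it is the same on both sides. This proves \eqref{eq:ramp2}.

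The same argument allows us to add further second-layer shields, because they commute with all first-layer shields. Further factors $s_P\simeq1$ may be added as well.

\emph{Two ways to read one network.} Take $p$ copies of the system, and let $g$ move copy $i$ to copy $i+1$. Put $X=X(t)^{\otimes p}$, $X'=X(t')^{\otimes p}$ and $V=T(X)$. By \eqref{eq:ramp1}, $T(X')\simeq\lambda^{-p^2}V$.

Let $g_j$ be the corresponding cyclic permutation of the $p$ environments of $s_j^{\otimes p}$. Then $gg_j$ commutes with $s_j^{\otimes p}$. Put $m_j=\lfloor t'_j\rfloor$ and $h=\prod_jg_j^{m_j}$. In $h^{-1}X'h$, the $j$-th shield with the $i$-th environment acts on copy $i+m_j$.

Now use the identity
\[
T(g\,X_0\otimes\dots\otimes X_{p-1})=T(X_{p-1}\cdots X_0),
\]
and move the $p$ parity operators to the left. Since $p$ is odd, this turns $T(gX)$ into $\cT(\tau)$ and $h^{-1}T(gX')h$ into $\cT(\tau+2\varphi)$, both with the same additional shields $s'$ and $s_P$. By \eqref{eq:ramp2},
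\[
h^{-1}T(gX')h\simeq\lambda^{-1}T(gX).
\]
Let $\gamma=X^{-1}gX$, $\gamma'=X'^{-1}gX'$ and $\tilde h=V^{-1}hV$. By Lemma~\ref{lem:causal}, the last relation becomes
\begin{equation}\label{eq:four}
\tilde h\,\gamma\,h^{-1}\simeq\lambda^{1-p^2}\gamma',\qquad\text{where}\quad h^p=\tilde h^p=\gamma^p=\gamma'^p=1.
\end{equation}

\emph{The action in the inner zone.} Put $x=\gamma h^{-1}$ and $y=\tilde h\gamma$. Away from the rays, $X$ and $V$ are on-site swaps and parities. There $h$, $\tilde h$ and $\gamma$ are products of cyclic permutations of $p$-tuples of layers, and they commute.

Consider a ray that bounds $Y_j$ and lies inside $Y_{j'}$. Let $g_*$ be the cyclic permutation of the $p$ slots of $s_{j'}^{\otimes p}$, and let $d=m_{j'}-m_j$. Near the ray, $V$ passes these slots through $s_j^{\otimes p}$ in place of the system, so it commutes with $g_*g_j$. Up to commuting on-site factors whose $p$-th power is $1$ and which commute with $g_*$ and $V$, we therefore have there
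\[
h=g_*^d,\qquad\tilde h=V^{-1}g_*^dV,\qquad
\gamma=\begin{cases}g_*&\text{if }t_j<t_{j'},\\ V^{-1}g_*V&\text{if }t_j>t_{j'}.\end{cases}
\]
The formula for $\gamma$ records which wires leave $X$ as the system. In the first case $d\in\{0,1\}$, and in the second $d\in\{-1,0\}$. So near every ray, at least one of $x$ and $y$ commutes with $h,\tilde h,\gamma$ and has trivial $p$-th power.

Let $x_i=\gamma^{-i}x\gamma^i$ and $y_l=\gamma^{-l}y\gamma^l$. By the above, $x_i$ and $y_l$ commute in the inner zone, and $x_i^p$ and $y_l^p$ act there near disjoint sets of rays. By Lemma~\ref{lem:words}, the group commutator of $x_i$ and $y_l$ is $\simeq$ a scalar, and the $p^2$-th power of this scalar is $1$. Finally,
\[
(\tilde h\gamma h^{-1})^p=y_0x_1\,y_1x_2\cdots y_{p-1}x_p,\qquad y_0\cdots y_{p-1}=\tilde h^p=1,\qquad x_1\cdots x_p=h^{-p}=1.
\]
So the $p$-th power of the left side of \eqref{eq:four} is a product of these commutators. Hence $\lambda^{p(1-p^2)}$ is a $p^2$-th root of unity.
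\end{proof}

\section{The twisted partition function}\label{sec:twisted}

\subsection{Definition}
Every term of $H$ is a sum of operators $r_v^\eps(1-a)$, where $a$ is a reset. So $e^{-tH}$ is the expectation of a time-ordered product of resets, which occur as independent Poisson processes with rates $r_v^\eps$; compare \cite{AN}.

We keep the resets $a_v$ and $a'_v$ with $r_v\le R$, during the time interval $(0,1)$. The event $a_v$ belongs to the sheet of $v$. We add the shields, with independent uniform times $t_j\in\R/2\Z$, and define
\[
Z=\E\big[\lambda^wW\big].
\]
Translating all times of sheet $j$ preserves their distribution, and it is equivalent to opposite changes of $\theta_{j-1}$ and $\theta_j$. Hence $Z$ depends only on $\theta=\sum_j\theta_j$. By \eqref{eq:w} and Proposition~\ref{prop:24},
\begin{equation}\label{eq:period}
Z(\theta+2)=\lambda Z(\theta),\qquad Z(\theta+48)=Z(\theta).
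\end{equation}

\subsection{A bound on networks}
We need two types of random networks, both with fixed shield times.
\begin{itemize}
\item[I.] The network just described, with arbitrary shifts.
\item[II.] The same with zero shifts and all times in $(0,1)$, and with the remaining resets of $H$ added at a fraction $s\in[0,1]$ of their rates.
\end{itemize}
An \emph{insertion} at $v$ is an additional event $O$ at a fixed time, supported in $B(v,Cr_v^{4\eps})$, with $\|O\|\le Cr_v$ and $\|O\Omega\|\le F(r_v)$. It acts on one layer, unless $r_v\ge3R$.

\begin{lemma}\label{lem:bound}
Consider a network of either type with $m\le N$ insertions, at sites $v_i$ such that the balls $B(v_i,r_{v_i}/10)$ are disjoint. Then, uniformly in $R\ge N$, in the shifts and in all fixed times,
\[
\E|W|\le C^N\prod_{i=1}^mF(r_{v_i}).
\]
\end{lemma}

\begin{proof}
Dilate all resets. A network without cycles is a matrix element of a circuit, so it is bounded by the product of the norms of its insertions. A link can be cut by summing over a basis of its site. So if cutting $M$ links destroys all cycles, the same bound holds with an extra factor $C^M$.

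\emph{Cutting cycles.} We only cut links that lie on cycles. Choose independent uniform numbers $r_1\in[0.7R,0.9R]$, $r_2\in[2.4R,2.6R]$ and $\omega_1\in[-\frac18,\frac18]$. Cut the links within distance $Cr^{4\eps}$ of the circles $r=r_1,r_2$ and of the rays $\omega\in\omega_1+\Z$. A link at radius $r$ is cut with probability at most $Cr^{4\eps-1}$.

Each remaining cycle lies in one of the regions bounded by these curves. The regions with $r>r_1$ lie well inside a shield in each layer, so they contain no cycle. Each region with $r<r_1$ has a consistent time modulo $1$, and every cycle in it passes through all times. There we also cut at a uniformly random time. Averaging over these choices shows that we can achieve
\begin{equation}\label{eq:M}
M\le\sum_{\text{links on cycles}}\big(1_{r\le0.9R}\cdot\text{duration}+Cr^{4\eps-1}\big).
\end{equation}

\emph{Good cells.} Divide space-time into cells. For $r\le0.9R$ they have diameter of order $r^{4\eps}$ and duration of order $r^{-8\eps}$. For $r>0.9R$ they have diameter of order $R^{20\eps}$ and cover the whole time circle. Let $N_Q$ be the number of events that touch a fixed enlargement of the cell $Q$.

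Ignore the insertions for the moment. Call $Q$ \emph{good} if $N_Q\le r$, and if every backward path that starts in $Q$ ends in an environment, within the enlargement and within one period. We claim that $Q$ is bad with probability at most $F(r)$. Apart from boundedly many shields, $N_Q$ is a Poisson variable with mean at most $Cr^{41\eps}$. So we only need to consider the paths.

Let $r\le0.9R$. Events touch a given site at a rate of order $r^{9\eps}$. Going backwards, a path survives the next event only if the site is within $Cr^\eps$ of the boundary of that reset. This has probability at most $Cr^{-3\eps}$, and the path then continues from one of at most $Cr^{2\eps}$ sites. Weight each path by $\exp(C^{-1}r^{9\eps}\cdot\text{duration})$. By the Markov property, the expected total weight of the paths that survive $n$ events is at most $(Cr^{-\eps})^n$. A path that leaves the enlargement lasts a time of order $r^{-8\eps}$ or survives $C^{-1}r^{3\eps}$ events. Both have probability at most $F(r)$. The starting points and the boundedly many shields contribute only polynomial factors.

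Let $r>0.9R$. A path that stays in the enlargement ends at a shield within one period. To leave the enlargement it must pass $n\ge C^{-1}R^{19\eps}$ events within one period. Up to a polynomial factor, the expected number of such paths is at most $(CR^{11\eps})^n/n!\le F(R)$. This proves the claim.

\emph{Exponential moments.} Now also call a cell bad if its enlargement meets an insertion. This adds at most $CN$ cells. Links on cycles lie entirely in bad cells. In a cell with $r\le0.9R$ the total duration of all links is at most $C$, and any cell meets at most $Cr^{40\eps}(N_Q+1)$ links. So \eqref{eq:M} gives
\[
M\le C\sum_{Q\text{ bad}}\big(1+r_Q^{-1/2}N_Q\big).
\]
Each exponential moment of $r_Q^{-1/2}N_Q$ is bounded uniformly in $Q$. The cells split into boundedly many classes, within each of which they are independent. By H\"older's inequality, for every fixed $q$,
\begin{equation}\label{eq:expM}
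\E\,e^{qM}\le C^N\prod_Q\big(1+F(r_Q)\big)\le C^N .
\end{equation}

\emph{Smallness of the insertions.} Let $G_i$ be the event that the cells containing the inputs of the $i$-th insertion are good in the original sense. The $G_i$ are independent, and each fails with probability at most $F(r_{v_i})$.

On $G_i$, the past of the insertion is a unitary circuit in $B(v_i,r_{v_i}/10)$. It contains no cut link and no insertion, and it starts from environments only. It therefore produces the same state on the inputs of $O_i$ as the following procedure: start from $\bO$, and apply in the order of their local times the dilations of the at most $Cr_{v_i}$ resets involved. The parities on the links are absorbed by replacing some dilations $s$ by $\Pi s\Pi$. By Lemma~\ref{lem:reset}, the result is within $F(r_{v_i})$ of $\bO$. So $O_i$ maps it to a vector of norm at most $F(r_{v_i})$.

These pasts are disjoint. We may apply them first, together with their insertions, and the norms multiply. Hence
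\[
|W|\le C^M\prod_i\big(F(r_{v_i})+Cr_{v_i}1_{G_i^c}\big).
\]
The lemma follows from the Cauchy--Schwarz inequality and \eqref{eq:expM}.
\end{proof}

\subsection{Derivatives}

\begin{proposition}\label{prop:Z}
\begin{enumerate}
\item $Z$ has $N/2$ continuous derivatives, and $|Z^{(N/2)}(\theta)|\le C^N$ uniformly in $\theta$ and $R\ge N$.
\item One can choose $R=R(N)$ so that $\cZ^{-1}Z^{(m)}(0)\to(iJ)^m$ as $N\to\infty$, for every $m\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For any $m\le N/2$ distinct, pairwise non-adjacent seams, $Z^{(m)}=\partial_{\theta_{j_1}}\cdots\partial_{\theta_{j_m}}Z$. For a fixed configuration, $\lambda^wW$ is piecewise constant in $\theta_j$. It jumps only when two overlapping events from the sheets $j$ and $j+1$ have equal local times modulo $1$. No event is involved at two of the chosen seams.

By the multivariate Mecke formula \cite[Thm.~4.4]{LastPenrose}, the mixed derivative is a sum of expectations of networks of type I. Each chosen seam $j$ contributes one of the following.
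\begin{itemize}
\item[(a)] Two Poisson events cross. Their sum is the insertion of $\sum_{u\in V_j,\,v\in V_{j+1}}[k_v,k_u]=iI_j^R$, integrated over its time.
\item[(b)] A Poisson event $a_v$ crosses a shield. This gives, up to sign, the difference between inserting $k_v$ just before and just after the shield. Here $r_v\ge R/3$.
\item[(c)] The shields $A_j$ and $A_{j+1}$ cross, at $u_j=0$ or $u_j=1$. Each case gives, with weight $\frac12$, the difference of the two one-sided limits.
\end{itemize}
The resulting expression is continuous in the shifts by dominated convergence, since further coincidences have probability zero. The sum of $F(r)$ over all insertions at one seam is bounded. So Lemma~\ref{lem:bound} proves the first item.

For the second item, set all shifts to zero and fix $N$, $m$ and $\rho$. Let $R\to\infty$ along the subsequence of Section~\ref{sec:phase}. We make four replacements.

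First, discard the terms containing (b), and replace $I_j^R$ by $I_j^\rho$. By Lemma~\ref{lem:bound}, the error is at most $C^N(F(\rho)+F(R))$.

Second, use at most $N$ flips to bring all shield times into $(0,1)$, which makes $w=0$. The gates that prepare the vectors $\xi,\xi'$ contain no link on a cycle. So a flip changes $\lambda^wW$ by at most $C^M\|\lambda^w\xi-\lambda^{w'}\xi'\|\prod_i\|O_i\|$. By Lemma~\ref{lem:flip} and \eqref{eq:expM}, the error tends to zero.

Third, switch on the remaining resets of $H$, through the networks of type II. The derivative in $s$ inserts one of the remaining terms of $H$, at some radius $r>R$. By Lemma~\ref{lem:bound}, the error is at most $C^NF(R)$.

The Poisson expectation is now the trace of a product of factors $e^{-tH}$ with total time $1$, insertions and shields. Fourth, remove the shields one by one, always choosing one that is next to a time gap. Each shield $A$ satisfies $\varrho(1-A)\le F(R)$, by \eqref{eq:basic} and Lemmas~\ref{lem:reset} and~\ref{lem:cold}. By H\"older's inequality and \eqref{eq:ALT}, the error divided by $\cZ$ is bounded and tends to zero for almost all choices of the times.

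After this, the two one-sided limits in (c) cancel, and only (a) remains. With \eqref{eq:Zlower} we obtain
\[
\limsup_{R\to\infty}\big|\cZ^{-1}Z^{(m)}(0)-i^m\langle I^\rho_{j_1};\dots;I^\rho_{j_m}\rangle\big|\le C^NF(\rho).
\]
Choose $\rho(N)\ge N$ and then $R(N)$ so large that this difference is at most $1/N$, for all $m\le N/2$ and all choices of seams. Averaging over the seams and applying Lemma~\ref{lem:moments} finishes the proof.
\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
Put $c(\psi)=12J/\pi$, with $J$ from Proposition~\ref{prop:J}. On a square the Gibbs state of $H$ is a product over the two layers, so the proposition gives the stated limit for $T=1$. For general $T$, note that $K_L/T$ is again an edge Hamiltonian, with current $\cJ_L/T^2$. It remains to show that $J\in\frac\pi{24}\Z$.

By \eqref{eq:period}, $Z(\theta)=\sum_qz_qe^{iq\theta}$, where $q$ runs over $\frac\pi{24}\Z$. By Proposition~\ref{prop:Z} and \eqref{eq:Zlower}, there is a constant $C_0\ge1$, independent of $N$, such that
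\[
|z_q|\le\cZ\,(C_0/|q|)^{N/2}\qquad(q\ne0).
\]
Let $Q$ be the monic polynomial whose roots are the $q\in\frac\pi{24}\Z$ with $|q|\le2C_0$. It does not depend on $N$. Therefore
\[
Q(J)=\lim_{N\to\infty}\cZ^{-1}\big(Q(-i\partial_\theta)Z\big)(0)=\lim_{N\to\infty}\cZ^{-1}\sum_{|q|>2C_0}z_q\,Q(q)=0 .
\]
Hence $J\in\frac\pi{24}\Z$, that is, $c(\psi)\in\frac12\Z$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:index}}
The termwise sum of edge Hamiltonians for $\psi_1$ and $\psi_2$ is an edge Hamiltonian for $\psi_1\otimes\psi_2$, and the currents add. This is the first item.

Let $\psi=\phi\circ\alpha$. Then we can use the commuting operators $h_y=\alpha^{-1}(n^0_y)$ in \eqref{eq:example}. So $\|[k_x,k_y]\|\le F(\delta_x)$, with $F$ independent of $r_0$, and $\|\cJ_L\|\le F(r_0)$. Since $r_0$ is arbitrary, $c(\psi)=0$. Two states in the same phase have a common inverse $\psi'$ up to product states. By additivity, both have central charge $-c(\psi')$. This is the second item.

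The third item is proved in the appendix. By Theorem~\ref{thm:main}, $2c$ is a homomorphism from $\mathrm{Inv}$ to $\Z$. It maps the $p+ip$ state to $1$, which gives the fourth item. \hfill$\Box$

\appendix
\section{Appendix: free fermions}

For Majorana operators $\gamma_a$ and a self-adjoint matrix $A=-\bar A$, put $\hat A=\frac14\sum_{a,b}A_{ab}\gamma_a\gamma_b$. This map preserves commutators. In the Gibbs state of $\hat A$, the expectation of $\hat B$ is $\frac12\Tr(B\,n_T(A))$, where $n_T(E)=(1+e^{E/T})^{-1}$.

Let $\psi$ be the ground state of $\hat Q$, where $Q=Q^*=-\bar Q$ is translation invariant, has a rapidly decaying kernel, and satisfies $Q^2=1$. Let $Q_\pm=\frac12(1\pm Q)$. Compress $Q$ to a half-plane and decompose it in the momentum $q$ along the edge, oriented with the bulk on the left. This gives a loop of self-adjoint Fredholm Toeplitz operators. By the bulk-edge correspondence \cite{PSB}, its spectral flow is the Chern number $\nu$; this fixes our sign convention.

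The quadratic evolution with generator $Q\otimes\sigma_x$ rotates $Q\otimes\sigma_z$ into the on-site operator $1\otimes\sigma_y$. So $\psi$ is invertible. In Section~\ref{sec:example} we may replace $n^0_y$ by the particle number at $y$, which dominates it. Up to a constant, $h_y$ is then quadratic, with matrix $Q_+1_yQ_+-Q_-1_yQ_-$. Hence $k_x=\hat A_x+\text{const}$.

Seen from the midpoint of a side of $\Lambda_L$, the matrices $\sum_xA_x$ converge to an operator $A$ on a half-plane. Its range and its entries grow like small powers of the depth. So finitely supported vectors form a core, and the convergence holds in the strong resolvent sense. By \eqref{eq:small}, the mean current through the ray converges to that of the half-plane.

Up to terms that decay rapidly with the depth,
\[
A=Q_+DQ_+-Q_-DQ_-,
\]
where $D\asymp\delta^{3\kappa}$ is a function of the depth with $D(\delta+1)/D(\delta)\to1$. So for every $s$, the operator $D^sA(q)D^{-s-1}$ is a compact perturbation of the Toeplitz operator. It follows that $A(q)^m$ has the same domain as $D^m$. In particular, Schwartz functions of $A(q)$ have rapidly decaying kernels.

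For almost every $\mu$, all crossings of $A(q)-\mu$ are regular \cite{RS}. The map $D^{1/2}$ identifies their kernels and crossing forms with those of $D^{-1/2}(A(q)-\mu)D^{-1/2}$. So the spectral flow of $A(q)$ is $\nu$.

The current per unit length has the matrix $i[A,\sum_xx_\parallel A_x]$, where $x_\parallel$ is the coordinate along the edge. In momentum space this is $\frac12(A\,\partial_qA+\partial_qA\,A)$, plus a commutator with $A(q)$ that does not contribute. We subtract the currents at the temperatures $1$ and $T$. With the Schwartz function $G=n_1-n_T$, Theorem~\ref{thm:main} gives
\[
\frac\pi{12}\,c\,(1-T^2)=\frac12\int_0^{2\pi}\frac{dq}{2\pi}\,\Tr\big(G(A)\,A\,\partial_qA\big)
=\frac\nu{4\pi}\int_\R E\,G(E)\,dE=\frac{\pi\nu}{24}\,(1-T^2).
\]
Hence $c=\nu/2$.

\end{document}
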